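\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\ocal}{\mathcal O}
\newcommand{\fcal}{\mathcal F}
\newcommand{\rcal}{\mathcal R}
\newcommand{\xcal}{\mathcal X}
\newcommand{\zcal}{\mathcal Z}
\newcommand{\af}{\mathfrak a}
\newcommand{\sx}{\mathsf x}
\newcommand{\sy}{\mathsf y}
\newcommand{\KE}{\mathrm{KE}}
\newcommand{\ddbar}{\sqrt{-1}\partial\bar\partial}
\newcommand{\logt}{\big|\log|t|\big|}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\SL}{SL}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
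\numberwithin{equation}{section}

\title[Balanced embeddings of degenerating families]{Balanced embeddings of degenerating families of K\"ahler-Einstein manifolds of negative curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a canonically polarized manifold has a balanced $k$-canonical embedding once $k$ exceeds a constant depending only on its dimension. For an arbitrary algebraic degeneration of such manifolds, we then prove that the Chow semistable models converge to the KSBA stable model as $k\to\infty$. In particular, although the GIT compactifications of the moduli space need not stabilize, their polarizations converge to the CM polarization of the KSBA compactification.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a complex projective manifold of dimension $n$ with $K_X$ ample, and let $\omega_{\KE}$ be its K\"ahler-Einstein metric, with $\mathrm{Ric}(\omega_{\KE})=-\omega_{\KE}$. For large $k$, a basis $s=(s_1,\dots,s_N)$ of $H^0(X,kK_X)$ embeds $X$ in $\C\PP^{N-1}$ and induces the metric $\frac1k\ddbar\log\sum|s_i|^2$. There are two natural choices of basis. A basis that is orthonormal with respect to $\omega_{\KE}$ gives a \emph{Bergman embedding}. A basis that is orthonormal, up to a common factor, with respect to its own Fubini-Study metric and volume form gives a \emph{balanced embedding}. Since $\mathrm{Aut}(X)$ is finite, a theorem of Zhang \cite{Zh} says that a balanced embedding exists exactly when $(X,kK_X)$ is Chow stable. It is then unique up to unitary transformations. Donaldson related the two choices.

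\begin{theorem}[\cite{Do}]\label{thm-don}
There is $k_0(X)$ such that $(X,kK_X)$ has a balanced embedding for all $k\ge k_0(X)$. The induced metrics converge smoothly to $\omega_{\KE}$ as $k\to\infty$.
\end{theorem}

The proof perturbs the Bergman embedding, using the asymptotic expansion of the Bergman kernel. It loses all uniformity when $X$ degenerates. The Bergman embeddings themselves were controlled along non-collapsing sequences by Donaldson-Sun \cite{DS}. In the collapsing case, J.~Sun \cite{Su1} showed that they converge, along a subsequence, to the embedded central fiber together with bubbles, provided the total space is smooth and the central fiber has only double crossings. Normal crossing limits are studied in \cite{Su2}.

For balanced embeddings, two questions arise. The first is whether there is a level $k$ that works for all manifolds at once. For curves, Mumford \cite{Mu} proved that every $k\ge3$ works. For surfaces, Gieseker \cite{Gi} proved asymptotic Hilbert stability with the Hilbert polynomial fixed. Our first theorem answers the question in every dimension.

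\begin{theorem}\label{thm-1}
For each $n$ there is $k_0(n)$ such that, for every canonically polarized manifold $X$ of dimension $n$ and every $k\ge k_0(n)$, the pair $(X,kK_X)$ is Chow stable, and hence has a balanced embedding.
\end{theorem}

The main point is that $k_0$ does not depend on the volume of $X$, so a single level serves infinitely many moduli spaces. We know of no earlier bound of this kind for $n\ge2$. For comparison, the recent effective bound of Z.~Li for K3 surfaces \cite{Li} grows with the degree, and for general K-polystable polarizations there is no uniform level even on a fixed variety \cite{DLY}.

The second question is how the limit of the balanced embeddings, which is a Chow semistable cycle, is related to the stable limit. Recall that a flat projective morphism $f:\xcal\to S$ to a smooth algebraic curve is a \emph{stable family}, in the sense of Koll\'ar, Shepherd-Barron and Alexeev (KSBA), if $K_{\xcal/S}$ is $\mathbb Q$-Cartier and $f$-ample and $(\xcal,X_c)$ is log canonical for every fiber $X_c$. Every algebraic family of canonically polarized manifolds over a punctured curve extends to a stable family after a finite base change \cite{Ko}. For curves, the Chow limit is the stable limit when $k\ge5$ \cite{Mu}. Koll\'ar asked whether the Chow limits also stabilize in higher dimension. Wang-Xu \cite{WX} proved that they can only stabilize to the stable limit, and deduced that they need not stabilize, even for surfaces in $\PP^3$. We show that the Chow semistable models nevertheless always converge to the stable model.

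Let $f:\xcal\to S$ be a stable family with smooth connected general fiber, and let $t$ be a local parameter at a point $0\in S$. We call $k$ \emph{admissible} if $kK_{\xcal/S}$ is Cartier. Let $s=(s_1,\dots,s_N)$ be a local frame of $f_*\ocal(kK_{\xcal/S})$ at $0$. For $t\neq 0$ small, let $\omega_{t,k}$ and $\omega_{t,\KE}$ be the balanced and the K\"ahler-Einstein metrics on $X_t$. We compare metrics by Aubin's functional
$$I(\omega,\omega_\varphi)=\frac1{\int\omega^n}\int\varphi\,(\omega^n-\omega_\varphi^n),\qquad \omega_\varphi=\omega+\ddbar\varphi .$$
We can now state the main result.

\begin{theorem}\label{thm-main}
Let $\delta>0$. The following hold for every sufficiently large admissible $k$.
\begin{itemize}
\item[(1)] Let $A\in\SL_N(\C((t^{1/d})))$, where $d\geq1$ is arbitrary. If the cycles embedded by $As$ have a Chow semistable limit at $t=0$, then every entry of $A$ has $\ord_t\ge-\delta k$.
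\item[(2)] If $A_t\in\SL_N(\C)$ and $A_ts$ is balanced on $X_t$, then $\|A_t\|=O(|t|^{-\delta k})$ as $t\to0$.
\item[(3)] For $|t|$ small enough, $I(\omega_{t,k},\omega_{t,\KE})\le\delta\logt$.
\end{itemize}
\end{theorem}

\begin{remark}\
\begin{itemize}
\item The scales in the theorem are those that distinguish polarized models of the family. A fixed normal ample model other than the stable one would give poles of order comparable to $k$ in (1), and growth comparable to $\logt$ in (3). So the theorem is a non-Archimedean counterpart of the convergence in theorem \ref{thm-don}. See \cite{Go} for non-Archimedean balanced metrics and the case of totally degenerate abelian varieties.
\item The central fiber is an arbitrary smoothable stable variety, and collapsing is allowed. We cannot take $\delta=0$ in (1), because $A$ must have a pole whenever $X_0$ is Chow unstable, as in \cite{WX}.
\item We do not obtain a rate of convergence, nor a description of the individual components of the limit cycle for fixed $k$.
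\end{itemize}
\end{remark}

There is also a global statement. Let $f:\xcal\to S$ be a stable family over a smooth projective variety of any dimension \cite{Ko}, with smooth connected general fiber. The $k$-canonical Chow forms define a rational map from $S$ to the GIT quotient by $\SL_N$ of the projective space containing them. Let $\lambda_k\in N^1(S)_{\mathbb Q}$ be the pull-back of the polarization induced by $\ocal(1)$.

\begin{theorem}\label{thm-3}
As $k\to\infty$ through admissible values, $2k^{-n}\lambda_k$ converges to the CM class $f_*\big(K_{\xcal/S}^{n+1}\big)$.
\end{theorem}

Since $S$ may be replaced by any smooth blow-up, the convergence holds on all birational models.

\

Here is the idea of the proofs. All three theorems come from one inequality, theorem \ref{thm-rr}. It bounds the colength of an arbitrary lattice of sections from below by the first two terms of the Riemann-Roch formula. The error is relative to the colength, and it is independent of both the volume of the fibers and the depth of the lattice. The first independence gives theorem \ref{thm-1}, and the second allows us to treat Chow semistable models about which nothing is known in advance.

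The inequality is a global, second order form of Lech's inequality \cite{Le}, whose relevance to stability was found by Mumford \cite{Mu}. We prove it in characteristic $p$, by comparing ordinary powers of an ideal with Frobenius powers, as is usual in Hilbert-Kunz theory \cite{Ha,Tr}. The second term comes from explicit generators of the Frobenius push-forward along the ramification divisor of a general projection. The errors are controlled by a variant of Green's restriction theorem \cite{Gr}. The second term has a favorable sign for the same reason that canonically polarized varieties are K-stable \cite{Od,BHJ}.

\

The article is organized as follows. In section \ref{sec-2} we state the inequality and prove the restriction estimates. In section \ref{sec-3} we construct the generators and prove the inequality. In section \ref{sec-4} we prove theorems \ref{thm-1}, \ref{thm-main} and \ref{thm-3}.

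\section{Setting-up}\label{sec-2}

\subsection{Lattices and the main inequality}

Let $\Bbbk$ be an algebraically closed field. Let $S=\operatorname{Spec}\ocal$ be a smooth affine curve, and let $t\in\ocal$ generate the ideal of a point $0$. Let $\zcal$ be a smooth variety of dimension $r=n+1$, projective over $S$, with geometrically integral generic fiber. The fiber $Z_0$ over $0$ is arbitrary. In sections \ref{sec-2} and \ref{sec-3} we write $K=K_\zcal$.

\begin{definition}
A line bundle $L$ on $\zcal$ is \emph{$m$-positive} if $jL+iK$ is very ample over $S$ and has no higher cohomology whenever $j\ge m\max(|i|,1)$. We call these bundles $jL+iK$ \emph{positive}.
\end{definition}

The positive bundles lie in the semigroup generated by $L$ and $mL\pm K$. By Serre's theorems, all but finitely many non-negative combinations of three ample bundles are very ample and have no higher cohomology. So every ample $L$ is $m$-positive for large $m$, and $m$-positivity is preserved by general reduction modulo $p$.

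Let $d\ge1$ be invertible in $\Bbbk$. Put $\ocal'=\ocal[\tau]/(\tau^d-t)$ and $\zcal'=\zcal\otimes_\ocal\ocal'$. We write $\ell=\frac1d\dim_\Bbbk$, and we also divide by $d$ all intersection numbers and volumes on models of $\zcal'$.

Fix $D_0=kL+iK$ with $|i|\le m$. A \emph{lattice} is an $\ocal'$-submodule $W'\subset H^0(\zcal',D_0)$ whose quotient is killed by a power of $t$. Let $\af$ be its base ideal, and let $E$ be the Cartier divisor defined by $\af$ on its blow-up. Then $M=D_0-E$ is globally generated. Here and below we omit pull-backs. We define
$$G=\frac{D_0^{n+1}-M^{n+1}}{(n+1)!},\qquad G_U=\frac{(D_0^n-M^n)\cdot U}{n!},\qquad \beta(D)=\frac{d-1}{d}\,\frac{D^n\cdot Z_0}{n!}.$$
The two differences are defined by factoring out the proper divisor $E=D_0-M$. For example, $(n+1)!\,G=\sum_{a=0}^nE\cdot M^aD_0^{n-a}$. We put $\beta=\beta(D_0)$.

\begin{theorem}\label{thm-rr}
There is $C=C(n,m)$ such that, if $L$ is $m$-positive and $k\ge C$, every lattice satisfies
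$$\ell\big(H^0(\zcal',D_0)/W'\big)\ \ge\ G-\tfrac12G_K-\beta-Ck^{-3/2}(G+k\beta).$$
\end{theorem}

In characteristic zero, we spread the data out over a finitely generated ring. A general closed fiber has the same colength and the same intersection numbers. So until the end of section \ref{sec-3} we assume that $\Bbbk$ is uncountable of characteristic $p>0$, with $p\nmid d$.

In these two sections, $C$ and the constants in $O(\cdot)$ depend only on $n$ and $m$, and $k$ is large in terms of $n$ and $m$. For $D=jL+iK$, regarded as an element of $\Z^2$, let $|D|=|j|+|i|$. We call $D$ \emph{bounded} if $|D|\le C$, and \emph{near $kL$} if $|D-kL|\le k^{2/3}$.

If $U$ is nef over $S$, then $G_U\ge0$. Moreover $G_{D_0}\le rG$, and $\frac{C|U|}kD_0\pm U$ is nef for every $U$. Hence
\begin{equation}\label{e-GU}
|G_U|\le C|U|\,G/k .
\end{equation}

\subsection{Restriction to moving divisors}

Let $R$ be the $\Z^2$-graded ring with $R_D=H^0(\zcal,D)$. For a power $q$ of $p$, let $\fcal$ be the push-forward of $\ocal_\zcal$ by the $q$-th power Frobenius. It is locally free of rank $q^r$. Let $F$ be the graded $R$-module with
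$$F_D=H^0(\zcal,\fcal\otimes D)=H^0(\zcal,qD),$$
on which $u\in R$ acts as multiplication by $u^q$. If $D$ is positive, so is $qD$, and hence $\fcal\otimes D$ has no higher cohomology.

A \emph{standard module} is a graded quotient of a finite sum of copies of $R$ or of $F$, whose graded pieces have finite dimension over $\Bbbk$. A \emph{family} of degree $U$ is a morphism $\theta\mapsto u_\theta$ from an irreducible variety to a finite dimensional subspace of $R_U$. It is \emph{moving} if its members have no common zero. In that case $r+1$ general members have no common zero, by a dimension count.

The next lemma is proved by Green's induction \cite{Gr}. That the induction does not need a linear family was observed in \cite{Ca}.

\begin{lem}\label{lem-green}
Let $P$ be a standard module and $u_\theta$ a family of degree $U$. Let $a,l\ge0$ with $a+l>0$. Suppose that, for general $\theta_0,\dots,\theta_a$, the module $P/(u_{\theta_0},\dots,u_{\theta_a})P$ vanishes in the degrees $D-iU$, $0\le i<l$. Then for general $\theta$,
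$$\dim(P/u_\theta P)_D\le\frac a{a+l}\dim P_D .$$
\end{lem}

\begin{proof}
The cases $a=0$ and $l=0$ are clear, and we use induction on $a+l$. Let $h_0=\dim P_D$, and let $h_1$ be the generic value of the left hand side. Choose a general member $u'$, and then a general member $u$. Put $h_2=\dim(P/(u,u')P)_D$. The case $(a-1,l)$, applied to $P/u'P$, gives
$$h_2\le\frac{a-1}{a+l-1}h_1 .$$
Let $P'=P/(0:_Pu')$, so that $\dim P'_{D-U}=h_0-h_1$. Multiplication by $u'$ maps $(P'/uP')_{D-U}$ onto the kernel of $(P/uP)_D\to(P/(u,u')P)_D$. So the case $(a,l-1)$, applied to $P'$ in degree $D-U$, gives
$$h_1-h_2\le\frac a{a+l-1}(h_0-h_1).$$
Adding the two inequalities gives $(a+l)h_1\le ah_0$.
\end{proof}

\begin{lem}\label{lem-res}
Let $P$ be a standard module and let $D$ be near $kL$.
\begin{itemize}
\item[(1)] If $u_\theta$ is a moving family of bounded degree, then $\dim(P/u_\theta P)_D\le Ck^{-1}\dim P_D$ for general $\theta$.
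\item[(2)] Let $u_\theta,v_\theta$ be families of bounded degree, which are homogeneous polynomials of bounded degree in a vector $\theta\in\Theta$. Suppose that $\{\theta: u_\theta(z)=v_\theta(z)=0\}$ has codimension at least two for every $z\in\zcal$. Then $\dim(P/(u_\theta,v_\theta)P)_D\le Ck^{-2}\dim P_D$ for general $\theta$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Let $U$ be the degree of the family, and let $l=\lfloor k/C\rfloor$ with $C$ large. Then $D-iU$ is positive for $0\le i\le l+r$. The Koszul complex of $r+1$ general members is exact. Tensor it with $D-iU$ or with $\fcal\otimes(D-iU)$, for $0\le i<l$. By the vanishing of higher cohomology, its last map is surjective on global sections. So lemma \ref{lem-green} applies with $a=r$.

(2) Let $\Gamma$ be a binary form of degree $r$ with coefficients in $\Theta$. Let $Q_\Gamma\in R$ be the resultant of the binary forms $u_\Gamma$ and $v_\Gamma$. It is homogeneous of bounded degree. For fixed $z$, the pairs $(\Gamma,\lambda)$, $\lambda\in\PP^1$, with $u_{\Gamma(\lambda)}(z)=v_{\Gamma(\lambda)}(z)=0$ have codimension at least two. So $Q_\Gamma(z)\ne0$ for general $\Gamma$, and $Q_\Gamma$ is a moving family.

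The family $u_\theta$ is also moving, since otherwise the codimension hypothesis would fail. The values of a general $\Gamma$ at $r+1$ fixed points form a general element of $\Theta^{r+1}$. Hence, for general $\Gamma$, the family $\lambda\mapsto u_{\Gamma(1,\lambda)}$ is moving. Apply (1) to $P$ and $Q_\Gamma$, and then to $P/Q_\Gamma P$ and this last family. We obtain $\theta=\Gamma(1,\lambda)$ with
$$\dim(P/(Q_\Gamma,u_\theta)P)_D\le Ck^{-2}\dim P_D .$$
As $Q_\Gamma\in(u_\theta,v_\theta)$, the claim holds for this $\theta$. By semicontinuity it holds for general $\theta$.
\end{proof}

We apply this to the lattice. Let $R'=R\otimes_\ocal\ocal'$, let $J\subset R'$ be the ideal with $J_D=H^0(\zcal',\af\otimes D)$, and put
$$g(D)=\ell(R'_D/J_D).$$
Since $W'\subset J_{D_0}$, it suffices to prove theorem \ref{thm-rr} with $g(D_0)$ on the left hand side.

The module $R'/J$ is standard. A general member $u$ of a moving family of degree $U$ avoids the associated points of $\ocal_{\zcal'}/\af$. So it is a non-zero-divisor on $R'/J$, and $\ell(R'/(J,u))_D=g(D)-g(D-U)$ for all $D$. Let $U,U'$ be bounded and positive, and let $D$ be near $kL$. Using lemma \ref{lem-res}(1) once and twice respectively, we get
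\begin{gather}
0\le g(D)-g(D-U)\le Ck^{-1}g(D),\label{e-first}\\
g(D)-g(D-U)-g(D-U')+g(D-U-U')\le Ck^{-2}g(D).\label{e-second}
\end{gather}
Indeed, the left hand side of \eqref{e-second} is at most $\ell(R'/(J,u,u'))_D$.

\section{Construction of almost free bases}\label{sec-3}

\subsection{Generators along the ramification divisor}

Let $H=2mL$ and $B=K+(r+1)H$. Choose a finite dimensional space $V_1\subset R_{mL}$ that embeds $\zcal$ in a projective space over $\Bbbk$. Let $V_2\subset R_H$ be the span of the products of two elements of $V_1$, and let $\Theta=V_2^{r+2}$. For $\theta=(x_0,\dots,x_r,y)\in\Theta$ put $\sx_i=x_i/x_0$, $\sy=y/x_0$, and
$$b=x_0^{r+1}d\sx_1\wedge d\sx_2\wedge\dots\wedge d\sx_r,\qquad b_1=x_0^{r+1}d\sy\wedge d\sx_2\wedge\dots\wedge d\sx_r .$$
These are elements of $R_B$, given locally by determinants of $1$-jets. Let $h=(x_0b_1)^{2r}$. Where $h\neq0$, the functions $(\sy,\sx_2,\dots,\sx_r)$ are \'etale coordinates. Let $\partial^{(2)}_{\sy}$ be the second divided derivative in these coordinates, and define
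$$c=h^2\,\partial_{\sy}^{(2)}\sx_1,\qquad w=hc .$$

We need to control the denominators in Taylor expansions. Let $\operatorname{Spec}A\subset\zcal$ be an open set with \'etale coordinates $z_1,\dots,z_r$, on which $L$ is trivial. Let $T\phi=\phi(z+\xi)\in A[[\xi]]$ be the Taylor expansion of $\phi\in A$. Put
$$\eta_i=T\sx_i-\sx_i,\qquad \zeta=(T\sy-\sy,\eta_2,\dots,\eta_r).$$
These series have no constant term, and they lie in $A[[\xi']]$, where $\xi'=\xi/x_0^2$. The linear part of $\zeta$ in $\xi'$ is a matrix $\mathsf J$ with determinant $\epsilon=x_0^{r-1}b_1$. Substituting $\xi'=\epsilon\xi''$ gives
$$\operatorname{adj}(\mathsf J)\,\zeta/\epsilon^2=\xi''+(\text{higher order terms with coefficients in }A).$$
This relation can be inverted over $A$. As $\epsilon^2$ divides $h$, we conclude that
\begin{equation}\label{e-tame}
\xi_1,\dots,\xi_r,\ \eta_1\in A[[\zeta/h]].
\end{equation}
In the series $\eta_1$, the coefficient of $\zeta_1/h$ is $(h/b_1)b$, and the coefficient of $(\zeta_1/h)^2$ is $c$.

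\begin{lem}\label{lem-w}
The families $b$ and $w$ satisfy the hypotheses of lemma \ref{lem-res}(2).
\end{lem}

\begin{proof}
The computation above is also valid over the ring of polynomials on $\Theta$ with coefficients in $A$. So $c$ is regular and polynomial in $\theta$. Hence $w\in R_{6r(H+B)}$, and $w$ is homogeneous of degree $6r(r+2)$ in $\theta$.

Fix $z\in\zcal$. Since $V_2$ generates $1$-jets at $z$, the polynomial $\theta\mapsto b(z)$ is a generic determinant, and so it is irreducible. It remains to find $\theta$ with $b(z)=0$ and $w(z)\ne0$. Choose $v_0,\dots,v_r\in V_1$ with $v_0(z)\neq0$, such that the $v_i/v_0$, $i\geq1$, are coordinates centered at $z$. Then take $x_0=v_0^2$, $x_1=v_1^2$, $x_i=v_0v_i$ for $i\ge2$, and $y=v_0v_1$.
\end{proof}

In particular, for general $\theta$, the set $\{b=w=0\}$ has codimension at least two in $\zcal$. We assume this from now on.

We use two systems of sections of $\fcal$. The first consists of the monomials
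$$x^\alpha=x_0^{\alpha_0}\cdots x_r^{\alpha_r}\in F_{a_\alpha H},\qquad 0\le\alpha_i<q,\quad \textstyle\sum\alpha_i=qa_\alpha,\quad a_\alpha\in\Z .$$
There are $q^r$ of them, and $0\le a_\alpha\le r$. Each $\alpha_i$ takes every value equally often, so
\begin{equation}\label{e-mean}
q^{-r}\sum_\alpha a_\alpha=\frac{(r+1)(q-1)}{2q}.
\end{equation}
They define a map $\fcal_0=\bigoplus_\alpha\ocal(-a_\alpha H)\to\fcal$. It is an isomorphism where $b\ne0$, since $[x_0:\dots:x_r]$ is \'etale there. In particular it is injective.

The second system consists of the sections
$$e_{\mu,\nu}=x_0^{rq}\,\sx_1^{\mu_1}\cdots\sx_r^{\mu_r}\sy^\nu\in F_{rH},\qquad 0\le\mu_i<q,\quad \nu\in\{0,1\},\quad 2\mu_1+\nu<q .$$
Again there are $q^r$ of them. Those with $\nu=0$ are sections of $\fcal_0\otimes rH$, and at most $q^r/2$ have $\nu=1$.

Part (1) of the next proposition is a case of the theorem of Hochster-Huneke on Jacobian elements \cite{HH}. We include a direct proof. The point of part (2) is that the exponent is independent of $q$.

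\begin{proposition}\label{prop-gen}
Let $\Sigma$ be the divisor of $b$.
\begin{itemize}
\item[(1)] We have $b\fcal\subset\fcal_0$.
\item[(2)] The map $\ocal_\Sigma(-rH)^{\oplus q^r}\to\fcal|_\Sigma$ defined by the $e_{\mu,\nu}$ is injective, and its cokernel is killed by $w^{5r+2}$.
\end{itemize}
\end{proposition}

\begin{proof}
(1) Since $\fcal_0$ is locally free, we may ignore a set of codimension two. So consider a closed point where $b=0$ and $w\ne0$. Center the coordinates there, let $\hat A$ be the completed local ring, and let $A_0=\Bbbk[[\sx_1,\dots,\sx_r]]$. On the curve $\sx_2=\dots=\sx_r=0$, the function $\sx_1$ has order exactly two in $\sy$. By Weierstrass preparation, $\hat A=A_0\oplus A_0\sy$. If $\sy'$ is the other root of the quadratic equation of $\sy$, then $b$ is a unit times $\sy-\sy'$.

Write $\sy^q=a_0+a_1\sy$ with $a_0,a_1\in A_0$. Subtracting the conjugate equation gives $a_1=(\sy-\sy')^{q-1}$. The completion of $\fcal_0$ is the subring of $\hat A$ generated by $\hat A^q$ and $A_0$. It contains $A_0+A_0a_1\sy\supset a_1\hat A\supset b^q\hat A$. This proves (1), because $b$ acts on $\fcal$ as $b^q$.

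(2) We work on $\operatorname{Spec}A$, and we pull back by the Frobenius, which is faithfully flat. Let $\Lambda=A/(b^q)$. The pull-back of $\fcal|_\Sigma$ is
$$\mathcal A=\Lambda\otimes_{A^q}A=\Lambda[\xi]/(\xi_1^q,\dots,\xi_r^q),\qquad 1\otimes\phi\mapsto T\phi .$$
We have to show that $w^{(5r+2)q}\mathcal A$ lies in the $\Lambda$-span of the $Te_{\mu,\nu}$.

The element $w$ is a non-zero-divisor on $\Lambda$, so we may compute in $\mathcal A[1/w]$. Put
$$b'=\frac b{c^2},\qquad \upsilon_1=\frac{\zeta_1}{hc},\qquad \upsilon_i=\frac{\zeta_i}{hc^3}\ \ (i\ge2),\qquad \eta'=\frac{\eta_1}{c^3}.$$
Let $\Lambda'=\Lambda[b']$. As $b'^q=0$, we have $w^{2q}\Lambda'\subset\Lambda$. Consider the subring
$$\mathcal A'=\Lambda'[\upsilon]/(\upsilon_1^q,\dots,\upsilon_r^q)\subset\mathcal A[1/w].$$
By \eqref{e-tame} it contains $\mathcal A$. By the two coefficients computed after \eqref{e-tame}, it also contains $\eta'$, and
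$$\eta'\equiv\upsilon_1^2\mod(b',\upsilon_1^3,\upsilon_2,\dots,\upsilon_r).$$
Modulo $(b',\upsilon_2,\dots,\upsilon_r)$, the element $\upsilon_1^\nu\eta'^{\mu_1}$ is therefore $\upsilon_1^{2\mu_1+\nu}$ plus terms of higher order. This ideal is nilpotent. So by Nakayama's lemma, $\mathcal A'$ is generated over $\Lambda'$ by the elements
\begin{equation}\label{e-mon}
\upsilon_1^\nu\,\eta'^{\mu_1}\upsilon_2^{\mu_2}\cdots\upsilon_r^{\mu_r},
\end{equation}
where $(\mu,\nu)$ runs over the index set of the second system.

We now clear denominators, noting that $\nu+\sum\mu_i\le rq$. After multiplication by $w^{3rq}$, the element \eqref{e-mon} becomes a $\Lambda$-multiple of $\zeta_1^\nu\eta_1^{\mu_1}\cdots\eta_r^{\mu_r}$. By the binomial theorem, the latter is a combination of the $Te_{\mu',\nu'}$ with $\mu'\le\mu$ and $\nu'\le\nu$, with coefficients in $x_0^{-2rq}\Lambda$. As $x_0$ divides $w$, the total exponent needed is $2q+3rq+2rq$. This proves the claim about the cokernel.

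Finally, the map is a surjection between bundles of the same rank on $\Sigma\cap\{w\neq0\}$. Since $w$ is a non-zero-divisor on $\ocal_\Sigma$, the map is injective.
\end{proof}

\subsection{Colength estimates}

Let $F'=F\otimes_\ocal\ocal'$, and let $P=F'/JF'$. This is a standard module, since $J$ contains a power of $t$.

\begin{proposition}\label{prop-key}
For $D$ near $kL$ and every $q$,
$$(1-Ck^{-2})\,\ell(P_D)\le\sum_\alpha g(D-a_\alpha H)+\frac{q^r}2\big[g(D-rH)-g(D-rH-B)\big].$$
\end{proposition}

\begin{proof}
Choose $\theta$ general. Let $P^0\subset P_D$ be the image of $\sum_\alpha R'_{D-a_\alpha H}\,x^\alpha$. Then $\ell(P^0)\le\sum_\alpha g(D-a_\alpha H)$. By proposition \ref{prop-gen}(1), $P^0$ contains $(bP)_D$.

Let $P^1$ be the sum of $P^0$ and the images of the spaces $R'_{D-rH}\,e_{\mu,1}$. Modulo $P^0$, each of these images is a quotient of $(R'/(J,b))_{D-rH}$. Since $b$ is a general member of a moving family, $\ell(P^1/P^0)$ is at most the second term on the right hand side.

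We have $H^1(\zcal,D-rH-B)=0$, so sections of $D-rH$ on $\Sigma$ lift to $\zcal$. Hence proposition \ref{prop-gen}(2) shows that $P^1$ contains $(w^{5r+2}P)_D$. By lemma \ref{lem-w} and lemma \ref{lem-res}(2), applied to $b$ and $w^{5r+2}$, we get $\ell(P_D/P^1)\le Ck^{-2}\ell(P_D)$.
\end{proof}

To bound $\ell(P_D)$ from below we use ordinary powers of $\af$. Define
$$\gamma(D)=\liminf_{j\to\infty}\,j^{-r}\,\ell\big(R'_{jD}/H^0(\zcal',\af^j\otimes jD)\big).$$

\begin{lem}\label{lem-gamma}\
\begin{itemize}
\item[(1)] For $D$ near $kL$, we have $\gamma(D)\le\liminf_{q\to\infty}q^{-r}\ell(P_D)+\beta(D)$.
\item[(2)] For positive $U$ and integers $\lambda\ge0$, we have $\gamma(D_0+\lambda U)\ge G+\lambda G_U$.
\item[(3)] For integers $0\le\lambda=O(\sqrt k)$, we have $\gamma(D_0-\lambda L)\ge G-\lambda G_L-CG/k$.
\end{itemize}
\end{lem}

\begin{proof}
(1) Consider the map $F'_D\to R'_{qD}$ given by $\phi\otimes\tau^a\mapsto\tau^{qa}\phi$. It sends $(JF')_D$ into $H^0(\af^q\otimes qD)$. The numbers $qa$, $0\le a<d$, cover all residues modulo $d$. So the image contains $\tau^{q(d-1)}R'_{qD}$, and the cokernel has $\ell\le q\frac{d-1}d\operatorname{rank}R_{qD}=q^r(\beta(D)+o(1))$.

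(2) Let $D=D_0+\lambda U$. Compactify $\zcal'$ over the complete curve so that $D$ extends to a relatively ample bundle. Let $\bar D$ be this extension twisted by a large number of fibers. Then $\bar D$ and $\bar D-E$ are nef. The space $H^0(j\bar D)/H^0(\af^j\otimes j\bar D)$ injects into the quotient defining $\gamma(D)$. So asymptotic Riemann-Roch gives
$$r!\,\gamma(D)\ge(D_0+\lambda U)^r-(M+\lambda U)^r .$$
As a polynomial in $\lambda$, the right hand side has non-negative coefficients. Its first two terms give the claim.

(3) Let $D=D_0-\lambda L$ and $\sigma=(\lambda+1)/k$. Then $D-(1-\sigma)D_0=L+\sigma iK$ is ample. So for large $j$ and $j'=\lfloor(1-\sigma)j\rfloor$, multiplication by a general section of $jD-j'D_0$ embeds $R'_{j'D_0}/H^0(\af^j\otimes j'D_0)$ in $R'_{jD}/H^0(\af^j\otimes jD)$. With $\bar D_0$ chosen as in (2) and $\bar M=\bar D_0-E$, we obtain
$$r!\,\gamma(D)\ge(1-\sigma)^r\bar D_0^r-\vol\big((1-\sigma)\bar M-\sigma E\big).$$
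The function $\vol^{1/r}$ is concave on the big cone in every characteristic \cite{LM}. This implies the Khovanskii-Teissier inequality $\vol(Q)\le(Q\cdot\bar M^n)^r/(\bar M^r)^n$ for big $Q$. Thus
$$r!\,\gamma(D)\ge(1-\sigma)^r(\bar M^r+r!\,G)-\bar M^r\Big(1-\sigma-\sigma\frac{E\cdot M^n}{\bar M^r}\Big)^r .$$
Let the number of added fibers tend to infinity, so that $\bar M^r\to\infty$. Since $E\cdot M^n/n!=rG-G_{D_0}$, we get
$$\gamma(D)\ge(1-\sigma)^rG+\sigma(1-\sigma)^n(rG-G_{D_0})\ge G-\sigma G_{D_0}-C\sigma^2G .$$
Finally $\sigma^2=O(1/k)$, and $\sigma G_{D_0}=\lambda G_L+O(G/k)$ by \eqref{e-GU}.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-rr}]
Put $G^*=G+k\beta$. We may assume that $g(D_0)\le G+|G_K|$, since otherwise there is nothing to prove. By \eqref{e-GU},
\begin{equation}\label{e-up}
g(D_0)\le G+CG^*/k .
\end{equation}
For bounded positive $U$, let $\Delta_U=g(D_0)-g(D_0-U)$. We claim that
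\begin{equation}\label{e-slope}
\Delta_U=G_U+O(k^{-3/2}G^*).
\end{equation}

Let $\lambda=\lceil\sqrt k\,\rceil$, and consider the points $D=D_0+aU$ with $|a|\le\lambda$. By \eqref{e-first} we have $g(D)\le CG^*$ at these points. By \eqref{e-first} again, proposition \ref{prop-key} implies $q^{-r}\ell(P_D)\le(1+C/k)g(D)$. Also $\beta(D)\le2\beta$. So lemma \ref{lem-gamma}(1) gives
\begin{equation}\label{e-crude}
g(D)\ge\gamma(D)-CG^*/k .
\end{equation}
By \eqref{e-second}, the second differences of $a\mapsto g(D_0+aU)$ are at most $CG^*/k^2$. Summing them, we find
\begin{equation}\label{e-tangent}
g(D_0\pm\lambda U)\le g(D_0)\pm\lambda\Delta_U+CG^*/k .
\end{equation}
Now combine \eqref{e-up}, \eqref{e-crude} and \eqref{e-tangent}. With the plus sign, lemma \ref{lem-gamma}(2) gives
$$\Delta_U\ge G_U-Ck^{-3/2}G^* .$$
With the minus sign and $U=aL$, where $a\geq m$ is bounded, lemma \ref{lem-gamma}(3) gives
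$$\Delta_{aL}\le G_{aL}+Ck^{-3/2}G^* .$$
For general $U$, choose a bounded $a$ such that $aL-U$ is positive. By \eqref{e-second},
$$\Delta_U\le\Delta_{aL}-\Delta_{aL-U}+CG^*/k^2\le G_U+Ck^{-3/2}G^* .$$
This proves \eqref{e-slope}.

We insert \eqref{e-slope} in proposition \ref{prop-key} with $D=D_0$, and let $q\to\infty$. By \eqref{e-mean} and lemma \ref{lem-gamma}(1),(2),
$$G-\beta\le g(D_0)-\frac{r+1}2G_H+\frac12G_B+Ck^{-3/2}G^* .$$
Since $B=K+(r+1)H$, the two middle terms add up to $\frac12G_K$.
\end{proof}

\section{Balanced embeddings}\label{sec-4}

From now on $\Bbbk=\C$. Let $f:\xcal\to S$ be a stable family as in the introduction. We shrink $S$ so that it is affine, $t$ vanishes only at $0$, $dt$ vanishes nowhere, and the fibers other than $X_0$ are smooth. We now write $K=K_{\xcal/S}$, $V=K_{X_t}^n$ and $\kappa=V/n!$. The product family $X\times\mathbb A^1$ is a special case.

By Demailly's theorem \cite{De} and Kodaira vanishing, there is $m_0=m_0(n)$ such that $jK_{X_t}$ is very ample and has no higher cohomology for $j\ge m_0$ and $t\neq0$. For such $j$, the lower bound for the degree of a non-degenerate variety gives $0\le\chi(jK_{X_t})\le j^nV+n$. Interpolating at $n+1$ values of $j$ bounds all coefficients of the Hilbert polynomial by $C(n)V$. Hence
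\begin{equation}\label{e-N}
N=\kappa k^n\Big(1-\frac n{2k}+O(k^{-2})\Big),
\end{equation}
with a constant that depends only on $n$.

\subsection{The Chow weight of a lattice}

Let $k$ be admissible with $kK$ very ample over $S$, and let $W=H^0(\xcal,kK)$. Consider a lattice $W'\subset W\otimes\ocal'$, for any $d$. Near $0$ it is spanned by $t^{\rho_1}s_1',\dots,t^{\rho_N}s_N'$, where $s'$ is a local frame of $W\otimes\ocal'$ and $\rho_i\in\frac1d\Z$. We call $W'$ \emph{normalized} if $\min\rho_i=0$. Let $E$ and $M=kK-E$ be defined by its base ideal, and put
$$e_i=\frac{E\cdot M^i(kK)^{n-i}}{k^{n+1}V},\qquad \bar e=\frac1{n+1}\sum_{i=0}^ne_i,\qquad\bar\rho=\frac1N\sum_{i=1}^N\rho_i .$$
By Zariski's lemma, $E^2\cdot M^i(kK)^{n-1-i}\le0$. So $0\le e_0\le\dots\le e_n$. The \emph{Chow weight} of $W'$ is
$$\ch(W')=\bar\rho-k\bar e .$$
It does not change when $W'$ is multiplied by a power of $t$.

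Let $\rcal_t$ be the Chow form of $X_t$ in the frame $s$, chosen regular and non-zero at $t=0$. Let $A\in\SL_N(\C((t^{1/d})))$, and let $W'$ be the normalized lattice proportional to the span of $As$. The form $A\cdot\rcal$ is a Chow form for the embedding by $As$. The identification of the Chow line bundle with the Deligne pairing \cite[Theorem 1.4]{Zh} gives the first of the formulas
\begin{equation}\label{e-chow}
\ord_t(A\cdot\rcal)=-rk^nV\ch(W'),\qquad \ord_tA=-\bar\rho .
\end{equation}
The second follows from $\det A=1$. For a product family, the first formula yields Mumford's criterion \cite[Theorem 2.9]{Mu}: $(X,kK_X)$ is Chow stable if $\ch(W')>0$ for all normalized lattices $W'\ne W$ with $d=1$.

The expression that theorem \ref{thm-rr} controls is
$$\Psi(W')=\sum\rho_i-\frac{(kK)^{n+1}-M^{n+1}}{(n+1)!}+\frac{((kK)^n-M^n)\cdot K}{2\,n!}.$$
Its three terms are $N\ch(W')+Nk\bar e$, $\ -\kappa k^{n+1}\bar e$, and $\frac12\kappa k^n(r\bar e-e_n)$. We have $e_n-\bar e\ge(e_n-e_0)/r$. So by \eqref{e-N},
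\begin{equation}\label{e-psi}
\frac N{\kappa k^n}\ch(W')\ \ge\ \frac{e_n-e_0}{2r}+\frac{\Psi(W')}{\kappa k^n}-C(n)\frac{\bar e}k .
\end{equation}

\begin{proof}[Proof of theorem \ref{thm-1}]
Take $\zcal=\xcal=X\times\mathbb A^1$, $L=K$, $D_0=kK$ and $d=1$. Then $L$ is $(m_0+1)$-positive and $\beta=0$. Theorem \ref{thm-rr} gives $\Psi(W')\ge-C(n)\kappa k^{n-1/2}\bar e$ for $k\geq C(n)$.

Let $W'\ne W$ be normalized. Its base ideal is trivial at the generic point of $X\times\{0\}$, so $e_0=0$. Since $\bar e\le e_n$, inequality \eqref{e-psi} gives
$$\frac N{\kappa k^n}\ch(W')\ge\Big(\frac1{2r}-\frac{C(n)}{\sqrt k}\Big)e_n .$$
For $k\ge k_0(n)$ this is positive unless $e_n=0$. In that case $\bar e=0$, and $\ch(W')=\bar\rho>0$.
\end{proof}

\subsection{Degenerating families}

When $X_0$ is reducible, $e_0$ need not vanish. We replace its vanishing by a Poincar\'e inequality.

\begin{lem}\label{lem-poin}
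There is $C_0$, depending only on the family, such that every normalized lattice satisfies $e_0\le C_0(e_1-e_0)^{1/2}$.
\end{lem}

\begin{proof}
Fix a resolution $\tilde\xcal\to\xcal$. Pull $E$ back to a normal model that maps to $\tilde\xcal$, by a morphism $\phi$ of degree $d$, and let $\bar E=\frac1d\phi_*E$. By Zariski's lemma, the quadratic form $Q(E)=-E^2\cdot K^{n-1}$ is non-negative on divisors supported over $0$. By the projection formula, $E-\phi^*\bar E$ is orthogonal to $\phi^*\bar E$. Hence
$$Q(\bar E)\le Q(E)=k^2V(e_1-e_0).$$

Let $c_a$ be the coefficients of $\bar E$ along the strict transforms of the components of $X_0$. If a divisor over $0$ on $\tilde\xcal$ has $Q=0$, then its coefficients along these components are all equal. To see this, restrict it to the surface cut out by $n-1$ general pluricanonical divisors. This surface has connected fibers and meets all these components, and the restriction is a multiple of the fiber by Zariski's lemma. The divisors over $0$ on $\tilde\xcal$ form a finite dimensional space. So $|c_a-c_{a'}|\le C_1Q(\bar E)^{1/2}$, with $C_1$ depending only on the family.

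As $X_0$ is reduced and $W'$ is normalized, some $c_a$ is zero. The lemma follows, since $e_0\le\max_ac_a/k$.
\end{proof}

\begin{proposition}\label{prop-coer}
Let $\delta>0$. For every sufficiently large admissible $k$, there is a rational number $\Lambda>0$ such that all normalized lattices, for all $d$, satisfy
$$\ch(W')\ge-\delta,\qquad \bar\rho\le\delta k+\Lambda\ch(W').$$
\end{proposition}

\begin{proof}
Fix an integer $d_0$, to be chosen at the end. In this proof, $C'$ and the constants in $O(\cdot)$ may depend on the family and on $d_0$, but not on $k$, $d$ or $W'$.

The base change of $\xcal$ by $t=t_0^{d_0}$ is a stable family with smooth general fiber. So it has canonical, and hence rational, singularities \cite{Ko}. Let $\zcal$ be a projective resolution of it that is an isomorphism away from the central fiber. Then $K_\zcal=K+\Delta$, where $\Delta$ is effective and exceptional. Choose an ample bundle $L=aK-Y$ on $\zcal$, where $Y$ is an effective divisor whose support is the whole central fiber. Choose $m\ge a$ such that $L$ is $m$-positive. Write $k=ja+i$ with $0\le i<a$, and put
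$$D_0=jL+iK_\zcal=kK-Z,\qquad Z=jY-i\Delta .$$
For large $k$ we have $0\le Z\le a'k\operatorname{div}(t)$, with a fixed integer $a'$.

We may assume that $d_0$ divides $d$. All lengths and intersection numbers remain normalized with respect to $t$. Let $\Phi$ be defined as $\Psi$, but with $K_\zcal$ in place of the last factor $K$. Since $K^n\cdot\Delta=0$ and $M^n\cdot\Delta\ge0$, we have $\Psi(W')\ge\Phi(W')$.

Let $W_0=H^0(\zcal,D_0)\otimes\ocal'$, and let $W''=t^{a'k}W'\subset W_0$. The bundles $kK$ and $D_0$ have no higher cohomology on $\zcal$. So the colength of $W_0$ is given by $\chi(\ocal_Z(kK))$, and the Riemann-Roch theorem shows that $\Phi(W_0)=O(k^{n-1})$. By \eqref{e-N},
$$\Phi(W'')-\Phi(W')=a'k\Big(N-\kappa k^n+\frac n2\kappa k^{n-1}\Big)=O(k^{n-1}).$$

Now apply theorem \ref{thm-rr} to $W''\subset W_0$, with $j$ and $t_0$ in the roles of $k$ and $t$. Divide the inequality by $d_0$ to return to our normalization. Then the term $\beta$ is at most $\kappa k^n/d_0$, and $G\le\kappa k^{n+1}(\bar e+a')$. We get
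$$\Phi(W'')-\Phi(W_0)=\ell(W_0/W'')-G+\tfrac12G_{K_\zcal}\ge-\frac{\kappa k^n}{d_0}-C'k^{n-1/2}(1+\bar e).$$
So $\Psi(W')$ satisfies the same lower bound, with a larger $C'$.

Put $\iota=e_n-e_0$. By lemma \ref{lem-poin}, $\bar e\le\iota+C_0\sqrt\iota$. Therefore \eqref{e-psi} gives
$$\frac N{\kappa k^n}\ch(W')\ge\frac\iota{2r}-\frac1{d_0}-\frac{C'}{\sqrt k}(1+\iota).$$
For large $k$, it follows that
\begin{equation}\label{e-coer}
\ch(W')\ge\frac\iota{4r}-\frac2{d_0}.
\end{equation}
We also have $\bar e\le\delta/2+C_2\iota$, where the integer $C_2$ depends on $\delta$ and $C_0$ but not on $d_0$. Together with \eqref{e-coer}, this gives
$$\bar\rho=k\bar e+\ch(W')\le k\Big(\frac\delta2+\frac{8rC_2}{d_0}\Big)+(4rC_2k+1)\ch(W').$$
Both claims follow by choosing $d_0\ge16rC_2/\delta$.
\end{proof}

\begin{proof}[Proof of theorem \ref{thm-main}]
We may assume that $\delta$ is rational. Let $k\geq k_0(n)$ be as in proposition \ref{prop-coer}.

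(1) Write $A\cdot\rcal=t^\sigma\rcal'$, where $\rcal'$ is regular at $0$ and $\rcal'_0$ is semistable. Choose a homogeneous invariant $\Pi$ of positive degree with $\Pi(\rcal'_0)\ne0$. Then
\begin{equation}\label{e-inv}
\sigma\deg\Pi=\ord_t\Pi(A\cdot\rcal)=\ord_t\Pi(\rcal)\ge0 .
\end{equation}
By \eqref{e-chow}, $\ch(W')\le0$. So proposition \ref{prop-coer} gives $-\ord_tA=\bar\rho\le\delta k$.

(2) Put $\nu(A,t)=\|A\cdot\rcal_t\|^{1/(rk^nV)}$. We claim that there is $C_k$ such that, for all small $t\neq0$ and all $A\in\SL_N(\C)$,
\begin{equation}\label{e-arch}
\nu(A,t)\ge C_k^{-1}|t|^\delta,\qquad \|A\|\le C_k|t|^{-\delta k}\nu(A,t)^\Lambda .
\end{equation}
All functions here are semialgebraic. Suppose that one of the inequalities fails for every constant, arbitrarily close to $t=0$. By the curve selection lemma, there is an arc $(A(u),t(u))$, given by convergent Laurent series in a real variable $u$, along which $t\to0$ and the relevant ratio is unbounded. A formal change of variable gives $t=\tau^d$. We obtain an element of $\SL_N(\C((t^{1/d})))$ which, by \eqref{e-chow}, contradicts proposition \ref{prop-coer}. This proves \eqref{e-arch}.

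Let $\omega_t=\frac1k\ddbar\log|s|^2$ on $X_t$, and let $\varphi_A=\frac1k\log(|As|^2/|s|^2)$. Let $\mathcal E$ be the Monge-Amp\`ere energy relative to $\omega_t$, normalized by $\mathcal E(0)=0$ and $\mathcal E(\varphi+1)=\mathcal E(\varphi)+1$. Zhang \cite{Zh} defines a Chow norm $\|\cdot\|_{\mathrm{Ch}}$, comparable to any Hermitian norm, such that
\begin{equation}\label{e-energy}
\mathcal E(\varphi_A)=\frac2{rk^{n+1}V}\log\frac{\|A\cdot\rcal_t\|_{\mathrm{Ch}}}{\|\rcal_t\|_{\mathrm{Ch}}},
\end{equation}
and he shows that a balanced basis minimizes this quantity over $\SL_N(\C)$. Hence $\nu(A_t,t)$ is bounded above, and (2) follows from \eqref{e-arch}.

(3) Let $d\mathsf v_t$ be the probability measure proportional to $\omega_t^n$. We use the standard inequality
\begin{equation}\label{e-IJ}
I(\omega_t,\omega_t+\ddbar\varphi)\le r\Big(\int\varphi\,d\mathsf v_t-\mathcal E(\varphi)\Big).
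\end{equation}
By (2), $\varphi_{A_t}\le2\delta\logt+O(1)$. By \eqref{e-arch} and \eqref{e-energy}, $\mathcal E(\varphi_{A_t})\ge-2\delta\logt-O(1)$. Thus
$$I(\omega_t,\omega_{t,k})\le4r\delta\logt+O(1).$$
The functional $I$ is symmetric and satisfies the triangle inequality up to a dimensional factor \cite[Theorem 1.8]{BBEGZ}. Since $\delta$ is arbitrary, it remains to show that $I(\omega_t,\omega_{t,\KE})=o(\logt)$. Estimates of this kind are known (see \cite{PS}), and we give the short argument.

Let $\mu_t$ be the volume form $(\sum|s_i|^2)^{1/k}$. Write $\omega_{t,\KE}=\omega_t+\ddbar\psi_t$, where $e^{\psi_t}\mu_t$ is the probability measure proportional to $\omega_{t,\KE}^n$. After a base change, choose a semistable resolution $\pi:\zcal\to\xcal$ \cite{KKMS}. Write $K_\zcal=K+\Delta$, and let $\sigma_\Delta$ be a defining section of $\Delta$. In local coordinates with $t=z_0\cdots z_j$, the relative canonical bundle has the generator
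$$\Omega=\frac{dz_1}{z_1}\wedge\dots\wedge\frac{dz_j}{z_j}\wedge dz_{j+1}\wedge\dots\wedge dz_n,$$
and $\mu_t$ is comparable to $|\sigma_\Delta|^2|\Omega|^2$. So $\mu_t(X_t)=O(\logt^n)$. By the concavity of $\mathcal E$ and Jensen's inequality,
$$\mathcal E(\psi_t)\ge\int\psi_te^{\psi_t}\mu_t\ge-\log\mu_t(X_t)\ge-o(\logt).$$

The density of $e^{\psi_t}\mu_t$ with respect to $|\Omega|^2$ is plurisubharmonic and has integral at most one. Each point of $X_t$ is the center of a polydisc of fixed size in one of the coordinate systems $(\log z_1,\dots,\log z_j,z_{j+1},\dots,z_n)$. So the density is bounded, that is, $\psi_t\le O(1)-\log|\sigma_\Delta|^2$. The right hand side is $O(\logt)$ everywhere, and it is bounded outside any fixed neighborhood of $\pi(\Delta)$. The measures $d\mathsf v_t$ converge weakly to $d\mathsf v_0$, which gives no mass to $\pi(\Delta)$. Hence $\int\psi_t\,d\mathsf v_t\le o(\logt)$, and \eqref{e-IJ} completes the proof.
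\end{proof}

\begin{proof}[Proof of theorem \ref{thm-3}]
Complete intersections of very ample divisors span the numerical classes of curves on $S$. A very general such curve avoids the indeterminacy loci of the countably many rational maps under consideration. So we may assume that $S$ is a projective curve.

Evaluating an invariant of degree $l$ on the Chow forms of the fibers gives a section of a line bundle on $S$ of degree $lh_k$, where
$$h_k=(kK)^{n+1}-\frac{rk^nV}N\deg f_*\ocal(kK);$$
see \cite{Zh} or \cite[Section 2]{WX}. Since $\xcal$ is normal, the Riemann-Roch theorem gives
$$\deg f_*\ocal(kK)=\frac{k^{n+1}K^{n+1}}{(n+1)!}\Big(1-\frac{n+1}{2k}\Big)+O(k^{n-1}).$$
Together with \eqref{e-N}, this shows that $h_k=\frac12k^nK^{n+1}+O(k^{n-1})$.

We have $\deg\lambda_k=h_k-\sum_{c\in S}\sigma_c$, where $l\sigma_c$ is the common vanishing order at $c$ of these sections, for $l$ sufficiently divisible. By theorem \ref{thm-1}, $\sigma_c=0$ whenever $X_c$ is smooth and $k\ge k_0(n)$. At each of the finitely many other points, there is a matrix $A$ with semistable limit \cite[Lemma 5.3]{Mu}. Then $\sigma_c$ is the number $\sigma$ of \eqref{e-inv}. By \eqref{e-chow} and proposition \ref{prop-coer},
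$$0\le\sigma_c=-rk^nV\ch(W')\le rk^nV\delta$$
for any $\delta>0$ and all large admissible $k$. Therefore $2k^{-n}\deg\lambda_k\to K^{n+1}$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BBEGZ} R.~Berman, S.~Boucksom, P.~Eyssidieux, V.~Guedj and A.~Zeriahi, \emph{K\"ahler-Einstein metrics and the K\"ahler-Ricci flow on log Fano varieties}, J. Reine Angew. Math. 751 (2019).
\bibitem{BHJ} S.~Boucksom, T.~Hisamoto and M.~Jonsson, \emph{Uniform K-stability, Duistermaat-Heckman measures and singularities of pairs}, Ann. Inst. Fourier 67 (2017).
\bibitem{Ca} G.~Caviglia, \emph{A theorem of Eakin and Sathaye and Green's hyperplane restriction theorem}, in: Commutative Algebra, Lect. Notes Pure Appl. Math. 244, 2006.
\bibitem{DLY} T.~Delcroix, K.~L.~Lee and N.~Yotsutani, \emph{Spherical secondary polytopes and equivariant Chow polytopes}, arXiv:2611.41445.
\bibitem{De} J.-P.~Demailly, \emph{A numerical criterion for very ample line bundles}, J. Differential Geom. 37 (1993).
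\bibitem{Do} S.~Donaldson, \emph{Scalar curvature and projective embeddings, I}, J. Differential Geom. 59 (2001).
\bibitem{DS} S.~Donaldson and S.~Sun, \emph{Gromov-Hausdorff limits of K\"ahler manifolds and algebraic geometry}, Acta Math. 213 (2014).
\bibitem{Gi} D.~Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. 43 (1977).
\bibitem{Go} K.~Goto, \emph{Non-Archimedean balanced metrics and their application to totally degenerate abelian varieties}, arXiv:2606.15758.
\bibitem{Gr} M.~Green, \emph{Restrictions of linear series to hyperplanes, and some results of Macaulay and Gotzmann}, Lecture Notes in Math. 1389, 1989.
\bibitem{Ha} D.~Hanes, \emph{Notes on the Hilbert-Kunz function}, J. Algebra 265 (2003).
\bibitem{HH} M.~Hochster and C.~Huneke, \emph{Comparison of symbolic and ordinary powers of ideals}, Invent. Math. 147 (2002).
\bibitem{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal Embeddings I}, Lecture Notes in Math. 339, 1973.
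\bibitem{Ko} J.~Koll\'ar, \emph{Families of Varieties of General Type}, Cambridge Tracts in Math. 231, 2023.
\bibitem{LM} R.~Lazarsfeld and M.~Musta\c{t}\u{a}, \emph{Convex bodies associated to linear series}, Ann. Sci. \'Ec. Norm. Sup\'er. 42 (2009).
\bibitem{Le} C.~Lech, \emph{Note on multiplicities of ideals}, Ark. Mat. 4 (1960).
\bibitem{Li} Z.~Li, \emph{Chow stability of polarized K3 surfaces with ADE singularities}, arXiv:2611.17901.
\bibitem{Mu} D.~Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).
\bibitem{Od} Y.~Odaka, \emph{The Calabi conjecture and K-stability}, Int. Math. Res. Not. (2012).
\bibitem{PS} L.~Pille-Schneider, \emph{Hybrid convergence of K\"ahler-Einstein measures}, Ann. Inst. Fourier 72 (2022).
\bibitem{Su1} J.~Sun, \emph{Projective embedding of degenerating family of K\"ahler-Einstein manifolds of negative curvature}, arXiv preprint, August 2024.
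\bibitem{Su2} J.~Sun, \emph{Projective embedding of degenerating family of K\"ahler-Einstein manifolds with normal crossing limit}, arXiv:2609.03845.
\bibitem{Tr} V.~Trivedi, \emph{Hilbert-Kunz density function and Hilbert-Kunz multiplicity}, Trans. Amer. Math. Soc. 370 (2018).
\bibitem{WX} X.~Wang and C.~Xu, \emph{Nonexistence of asymptotic GIT compactification}, Duke Math. J. 163 (2014).
\bibitem{Zh} S.~Zhang, \emph{Heights and reductions of semi-stable varieties}, Compositio Math. 104 (1996).
\end{thebibliography}

\end{document}
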